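\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\let\epsilon\varepsilon
\let\phi\varphi

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\E{{\bf E}}
\def\P{{\bf P}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Completely positive entropy processes cannot be classified\\ on any infinite amenable group.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the stationary processes that are indexed by a countably infinite group $G$ and have completely positive entropy, the analogue of Kolmogorov's property. We ask whether they have to be Bernoulli and, if not, whether they can be classified up to isomorphism. We show that both answers are negative for every amenable group $G$, and more generally for every sofic one. There are continuum many non-isomorphic such processes of the same entropy, none of them a factor of an i.i.d.\ process, and their isomorphism relation is not Borel. The first statement was known for groups with an element of infinite order, and the second for $G=\Z$. With uniform mixing in place of completely positive entropy, the construction works on every countably infinite group.
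\end{abstract}

\section{Introduction}
Processes isomorphic to i.i.d.\ ones are classified by their entropy, whether they are indexed by the integers or by any other countably infinite amenable group \cite{ow}. Each of them has completely positive entropy, that is, no non-trivial factor of entropy zero. On the integers the converse is false \cite{orn,os}. Whether it is false on every infinite amenable group has remained an open problem. In this work we show that it is, and that on each such group isomorphism between processes of completely positive entropy cannot be decided by any Borel criterion.

To be precise, let $G$ be a countably infinite group with identity $e$; its elements are called {\em sites}. A {\em process} is a probability measure on $A^G$, where $A$ is a compact metric space, which is invariant under the shifts $(g\omega)(h)=\omega(g^{-1}h)$. A process is a {\em factor} of another one if it is its image under a measurable map commuting with the shifts. The two are {\em isomorphic} if this map can be chosen invertible up to null sets. A process is {\em Bernoulli} if it is i.i.d., and {\em free} if almost no $\omega$ is fixed by a shift $g\ne e$. Entropy is defined when $G$ is amenable or, more generally, sofic (see below). A process has {\em completely positive entropy} (cpe) if all of its non-trivial factors have positive entropy.

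Bernoulli processes are cpe on every sofic group \cite{kerr2}. Dooley, Golodets, Rudolph and Sinel'shchikov \cite{dgrs} took up the question of whether there are other cpe processes. They constructed uncountably many, with any prescribed entropy, on every amenable group that has an element of infinite order. Austin and Burton \cite{ab} constructed uncountably many on every sofic group with such an element. Both works start from examples on $\Z$ and co-induce them to $G$, so neither applies to torsion groups, such as $\bigoplus_\N\Z/2\Z$ or Grigorchuk's group. Our construction uses nothing about $G$ except that it is infinite.

As for classification, Foreman, Rudolph and Weiss \cite{frw} proved that isomorphism of ergodic processes on $\Z$ is not a Borel relation, and Gerber and Kunde \cite{gk} proved the same for cpe processes on $\Z$. For free ergodic actions of non-amenable groups non-Borelness was established by Gardella and Lupini \cite{gl}; see \cite{kech2} for the problem on a general group. We know of no earlier proof that covers all infinite amenable groups, even without the cpe requirement.

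We now fix the notation. Logarithms are natural, $H$ is Shannon entropy, and $\N=\{0,1,\dots\}$. The symbol $\beta$ stands for the Bernoulli process that carries an infinite string of fair bits at each site; every Bernoulli process is a factor of $\beta$. An {\em observable} is a measurable function $\xi$ on $A^G$ with finitely many values, and $\xi_g(\omega):=\xi(g^{-1}\omega)$. A process is {\em uniformly mixing} \cite{rw} if for every observable $\xi$ and every $\eta>0$ there is a finite set $U\subset G$ such that
\begin{equation}\label{eq:um}
H\big((\xi_g)_{g\in M}\big)\ge |M|\,(H(\xi)-\eta)
\end{equation}
for every finite $M\subset G$ for which the sets $gU$, $g\in M$, are disjoint. This property implies mixing.

A group is {\em sofic} if it has a {\em sofic approximation}. This is a sequence of finite sets $V_i$, $|V_i|\to\infty$, each equipped with permutations $w\mapsto w\cdot g$, $g\in G$, with the following property: for fixed $g,g'$, all but $o(|V_i|)$ points $w$ satisfy $(w\cdot g)\cdot g'=w\cdot(gg')$ and, if $g\neq g'$, also $w\cdot g\ne w\cdot g'$. Let $\alpha$ be an observable, $F\subset G$ a finite set and $\delta>0$. A labelling $x$ of $V_i$ by values of $\alpha$ is an {\em $(\alpha,F,\delta)$-model} if the distribution of $(x(w\cdot g))_{g\in F}$, for uniform $w\in V_i$, is within $\delta$ in total variation of that of $(\alpha_g)_{g\in F}$. For $\xi=q\circ\alpha$, let $m_i$ be the number of distinct labellings $q\circ x$ obtained from such models, and put
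$$
h(\xi,\alpha):=\inf_{F,\delta}\ \limsup_{i\to\infty}\ |V_i|^{-1}\log m_i .
$$
The {\em sofic entropy} of the process is $\sup_\xi\inf_\alpha h(\xi,\alpha)$; for amenable $G$ it is the usual entropy \cite{bow,kerr1,kl}. We use two facts from \cite{bow} about a process whose value at a site is discrete with finite Shannon entropy. Its entropy is at most this Shannon entropy, and taking the product with a Bernoulli process of entropy $b<\infty$ increases its entropy by $b$.

A {\em graph} is a set $\Gamma\subset\N\times\N$ of directed edges. A {\em homomorphism} from $\Gamma$ to $\Gamma'$ is a map $f:\N\to\N$ such that $(f(u),f(v))\in\Gamma'$ whenever $(u,v)\in\Gamma$. An analytic subset of a Polish space is {\em complete analytic} if every analytic set is its preimage under some Borel map. Such a set is not Borel. The linear orders on $\N$ that are not well-orders form a complete analytic set \cite{kech1}, and isomorphism of processes is an analytic relation \cite{kech2}.

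\section{Main results}

The theorem below encodes graphs in processes. Its proof borrows the loose motif of nested switches with resets from the construction that D.~Ryabko \cite{rya} used to show that $B$-processes cannot be discriminated. That construction has infinitely many switches, used more and more rarely. Random resets keep the process well mixed, and the parameters are chosen to defeat a given procedure on infinitely many scales. There a reset erases a whole switch, and each switch affects only a small part of the output, so that the limit is a $B$-process. Here a reset randomizes only one coefficient of a polynomial. As in Shamir's secret sharing \cite{sha}, this hides the switch from any single one of its children, while many children together still determine it.

Robust coding of each level in the one below goes back to Ornstein's example \cite{orn} and, in another setting, to G\'acs \cite{gacs}. We also use the counting argument behind Johnson's bound \cite{john} and the random oracle method \cite{bg}.

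\begin{theorem}\label{th}
Let $G$ be a countably infinite group and let $\epsilon>0$. One can assign to every graph $\Gamma$, continuously in $\Gamma$, a free process $\mu_\Gamma$ on $G$ with the following properties.
\begin{enumerate}
\item[(i)] The value of $\mu_\Gamma$ at a site is discrete and has Shannon entropy less than $\epsilon$. If $G$ is amenable then all the processes $\mu_\Gamma$ have the same entropy.
\item[(ii)] The process $\mu_\Gamma\times\beta$ is uniformly mixing. If $G$ is sofic then it is cpe with respect to every sofic approximation.
\item[(iii)] If $\Gamma$ and $\Gamma'$ are isomorphic then so are $\mu_\Gamma$ and $\mu_{\Gamma'}$.
\item[(iv)] If $\mu_\Gamma$ is a factor of $\mu_{\Gamma'}\times\beta$ then there is a homomorphism from $\Gamma$ to $\Gamma'$.
\end{enumerate}
\end{theorem}

The properties in (ii) pass to factors, so they hold for $\mu_\Gamma$ and for its product with any Bernoulli process. An ergodic non-atomic action with a countable generator of Shannon entropy less than $\log 2$ has a two-set generator \cite{sew}. Thus for $\epsilon\le\log2$ each $\mu_\Gamma$ is isomorphic to a binary process.

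\begin{corollary}\label{c1}
On every countably infinite amenable group and for every $h\in(0,\infty]$ there are continuum many pairwise non-isomorphic free cpe processes of entropy $h$, none of which is a factor of a Bernoulli process. The same holds for $0<h<\infty$ on every countably infinite sofic group with any fixed sofic approximation.
\end{corollary}
{\em Proof.} Take $\epsilon<h$. For an infinite set $P$ of primes, let $\Gamma_P$ be a disjoint union of directed cycles, one of each length $p\in P$. Multiply $\mu_{\Gamma_P}$ by a Bernoulli process so as to bring the entropy to $h$. A homomorphism from $\Gamma_P$ to $\Gamma_{P'}$ exists only if $P\subset P'$, so by (iv) these products are pairwise non-isomorphic. If one of them were a factor of $\beta$, then (iv) would give a homomorphism from $\Gamma_P$ to the graph with no edges. \hfill$\Box$

\begin{corollary}\label{c2}
For every countably infinite group, the set of pairs $(\Gamma,\Gamma')$ for which $\mu_\Gamma$ and $\mu_{\Gamma'}$ are isomorphic is complete analytic. Hence isomorphism of free uniformly mixing processes is not Borel. If the group is sofic, the same is true of free cpe processes. If it is amenable, the same is true of free cpe processes of any prescribed positive entropy.
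\end{corollary}
{\em Proof.} We use the familiar trees of descending sequences. For a linear order $R$ on a countably infinite set, let $T(R)$ be the tree whose vertices are the finite sequences $(l_1,i_1),\dots,(l_j,i_j)$ with $l_1>\dots>l_j$ in $R$ and $i_1,\dots,i_j\in\N$. Edges lead from each sequence to its extensions by one term. Let $R^+$ be $R$ with a copy of the negative integers placed on top. Numbering the vertices in a fixed order makes $T(R)$ and $T(R^+)$ graphs that are Borel functions of $R$.

If $R$ is a well-order, then $T(R^+)$ has an infinite directed path and $T(R)$ has none. By (iv), $\mu_{T(R^+)}$ and $\mu_{T(R)}$ are not isomorphic.

Otherwise $R$ and $R^+$ have the same largest well-ordered initial segment $R_0$. Say that a vertex has type $l_j$ if $l_j\in R_0$, and that all other vertices, including the root, have type $\infty$. In both trees a vertex of type $l\in R_0$ has infinitely many children of each type $l'<l$, and no others. A vertex of type $\infty$ has infinitely many children of each type in $R_0\cup\{\infty\}$. So the trees are isomorphic, and by (iii) the processes are too.

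This proves the first statement, and the next two follow from (ii). For the last one, take $\epsilon$ below the prescribed entropy and, using (i), multiply all the $\mu_\Gamma$ by one and the same Bernoulli process. \hfill$\Box$

\medskip
{\em Proof of Theorem~\ref{th}:}
There are five steps. In Step~1 we build processes with finitely many levels of switches; they depend on $\Gamma$ and on a parameter $\theta$. In Step~2 we use the resets to pass to the limit and to prove (i) and (ii), and in Step~3 we prove (iii). All of this holds for every $\theta$. In Step~4 we show that switches of arbitrarily high level can be decoded from a corrupted copy of the process. In Step~5 we choose $\theta$ so that, in the absence of a homomorphism, every local procedure for producing $\mu_\Gamma$ from $\mu_{\Gamma'}\times\beta$ fails on infinitely many levels.

\medskip
{\em Step 1.} We construct processes $Y^K_{\Gamma}$, $K\in\N$.

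{\em Step 1a.} Let $n$ be a power of 2, and for $k\in\N$ put
$$
N_k=n^{16^k},\qquad \Pi_k=\prod_{j<k}N_j\le N_k^{1/15},\qquad p_k=N_k^{-1/20},\qquad t_k=N_k^{3/5}.
$$
Note that $p_{k+1}=N_k^{-4/5}$ and $\Pi_{k+1}\le N_k^{16/15}$. Take $n$ so large that
\begin{gather}
t_k^2>192\,\Pi_{k+1}\quad\text{for all }k,\label{eq:n1}\\
\sum_{k\ge0}\Big(2(k+1)^2N_k^{-2/15}+\Pi_k\exp(-N_k^{1/5})\Big)\le p_0/2,\label{eq:n2}\\
\sum_{k\ge0}\Big(H(p_k,1-p_k)+7(k+1)^2p_k\log N_k\Big)<\epsilon.\label{eq:n3}
\end{gather}
This is possible for (\ref{eq:n2}) because its left side is $O(n^{-2/15})$, while $p_0=n^{-1/20}$.

Let $\F_k$ be the field with $N_k$ elements, and let $\F_{-1}=\{0\}$. Choose any set $L_k\subset G$ with $N_k$ elements and a bijection $a\mapsto\bar a$ from $L_k$ to $\F_k$. Put $D_0=\{e\}$ and $D_k=L_0L_1\cdots L_{k-1}$, so that $|D_k|\le\Pi_k$. The parameter is a sequence $\theta=(\theta_k)_{k\in\N}$ of functions $\theta_k:\F_k^2\to\F_k$.

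Pairs $c=(u,v)\in\N^2$ are called {\em channels}. A channel is {\em active} on the levels $k\ge\ell(c):=\max(u,v)$. Thus the set of channels active on level $k$ is $C_k:=\{0,\dots,k\}^2$.

{\em Step 1b.} To each site $g$ and level $k$ attach the following {\em inputs}, all of them independent:
\begin{itemize}
\item a bit that equals 1 with probability $p_k$, in which case we say that there is a {\em switch} of level $k$ at $g$;
\item a uniformly random ordering of $L_k$;
\item a uniform {\em name} $z^v_k(g)\in\F_k$ for each $v\le k$;
\item a uniform {\em reset} $r^c_k(g)\in\F_{k-1}$ for each $c\in C_k$.
\end{itemize}
The {\em link} of a switch of level $k$ at $g$ is the first $a\in L_k$, in the ordering at $g$, for which there is a switch of level $k+1$ at $ga$. The latter switch is the {\em parent} of the former, and the former is its {\em child}. If there is no such $a$, the link is $*$ and there is no parent. This has probability $(1-p_{k+1})^{N_k}\le\exp(-N_k^{1/5})$. The {\em ancestors} of a switch are the switch itself, its parent, the parent of its parent, and so on.

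{\em Step 1c.} In each active channel a switch of level $k$ has a {\em state}
$$
s=(a,x,z,z',\tau,r)\in\Sigma_k:=(L_k\cup\{*\})\times\F_k^4\times\F_{k-1}.
$$
For $k\ge1$ there are at most $N_k^6=N_{k-1}^{96}$ quintuples $(a,x,z,z',\tau)$. Fix an injective encoding of them by vectors $(\gamma_1,\dots,\gamma_{96})\in\F_{k-1}^{96}$, and associate with $s$ the polynomial
$$
P_s(X)=r+\gamma_1X+\dots+\gamma_{96}X^{96}
$$
over $\F_{k-1}$. The polynomials of two different states agree at no more than 96 points.

The state of a switch of level $k$ at $g$ in the channel $c=(u,v)$ is given by the following rules. The entry $a$ is its link, and $z=z^u_k(g)$, $z'=z^v_k(g)$, $r=r^c_k(g)$. The {\em tag} $\tau$ equals $\theta_k(z,z')$ if $(u,v)\in\Gamma$, and 0 otherwise. The {\em value} $x$ equals 0 if $a=*$, and otherwise
\begin{equation}\label{eq:val}
x=P_{s'}(\bar a),\quad\text{where $s'$ is the state of the parent in the channel $c$.}
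\end{equation}

To define $Y^K_\Gamma$, set all values on level $K$ to 0 and compute the states on the lower levels by these rules. At each site the process displays one symbol of $\Sigma_k\cup\{\Box\}$ for every $k$ and every $c\in C_k$. The symbol is the state of the switch, or $\Box$ if there is no switch or if $k>K$. The alphabet is thus a countable product of finite sets, and $Y_\Gamma^K$ is stationary.

To handle the product with $\beta$ at the same time, we add to the inputs at each site a string of fair bits. These bits are displayed next to the other symbols and affect nothing.

\medskip
{\em Step 2.} We let $K\to\infty$ and prove (i) and (ii).

{\em Step 2a.} A {\em window} is a pair $(W,m)$, where $W\subset G$ is finite and $m\in\N$. Its {\em content} consists of the symbols of levels at most $m$ and the first $m$ fair bits at the sites of $W$. An observable is {\em local} if it is a function of the content of a window. Local observables approximate every observable in probability.

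For $k\ge m$, let $A_k$ be the set of level $k$ ancestors of the switches in the window. Call the window {\em clean at $k$} if no two members of $A_k$ have the same parent. We have $|A_m|\le(m+1)|W|$ and $|A_{k+1}|\le|A_k|$, and the latter inequality is strict when the window is not clean at $k$. Therefore
\begin{equation}\label{eq:clean}
\sum_{k\ge m}\P(\text{the window is not clean at }k)\le(m+1)|W|.
\end{equation}
In particular, the terms of this series tend to 0. They depend only on the links, and not on $\Gamma$ or $\theta$.

The {\em $k$-censored content} is the content if the window is clean at $k$, and a dummy symbol otherwise. It is a local observable. Let $U$ be the finite set consisting of $e$, the sites of $W$, and all products $wa_ja_{j+1}\cdots a_i$ with $w\in W$, $j\le m$, $j\le i\le k$ and $a_l\in L_l$. We claim the following.
\begin{quote}
(A) For $K>k$, the distribution of the $k$-censored content under $Y^K_\Gamma$ does not depend on $K$. If the sets $g_1U,\dots,g_jU$ are disjoint, then the $k$-censored contents of the windows $(g_1W,m),\dots,(g_jW,m)$ are independent.
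\end{quote}

Indeed, condition on all inputs except the resets of level $k+1$. This determines the links, and hence which of the windows are clean. It also determines every entry of the states on level $k+1$ except the resets. Consider those members of the sets $A_k$ of the clean windows that have a parent. Their parents are distinct: within one window by cleanness, and across windows because they lie in disjoint sets $g_iU$. By (\ref{eq:val}), the value of such a member in a channel is the reset of its parent in that channel plus a quantity that is already determined. So these values are conditionally independent and uniform.

Consequently, the joint distribution of the censored contents does not change if these values are replaced by new independent uniform variables, attached to the same sites. After this replacement, the $i$th censored content is a function of variables attached to the sites of $g_iU$ only, and the function does not involve $K$. This proves (A).

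{\em Step 2b.} By (A) and (\ref{eq:clean}), the distribution of the content of every window converges as $K\to\infty$. The limit is a process of the form $\mu_\Gamma\times\beta$, and this defines $\mu_\Gamma$. The limit obeys the rules of Step~1c almost surely, its links, names and resets are distributed as in Step~1b, and it satisfies (A).

The joint distribution of the channels in $C_m$, over all levels, depends on $\Gamma$ only through $\Gamma\cap C_m$. Hence $\mu_\Gamma$ is continuous in $\Gamma$. The switches of level 0 form a non-trivial Bernoulli factor, so $\mu_\Gamma$ is free.

Almost surely a site carries finitely many switches, and $|\Sigma_k|\le N_k^7$. Thus the first part of (i) follows from (\ref{eq:n3}). For the second part, observe that the links, names and resets of the switches form a factor whose distribution does not depend on $\Gamma$. For any $K$, this factor and the symbols of levels at least $K$ together determine the process. If $G$ is amenable, the entropy of $\mu_\Gamma$ therefore exceeds that of this factor by at most a tail of the series (\ref{eq:n3}). Letting $K\to\infty$ shows that the two entropies are equal.

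{\em Step 2c.} Let $\xi$ be an observable of $\mu_\Gamma\times\beta$ and let $\eta>0$. By (\ref{eq:clean}), $\xi$ can be approximated in probability by functions $\psi$ of censored contents. By Fano's inequality we can arrange that $H(\xi|\psi)\le\eta$. If the sets $gU$, $g\in M$, are disjoint, then (A) gives
$$
H\big((\xi_g)_{g\in M}\big)\ge H\big((\psi_g)_{g\in M}\big)-|M|H(\psi|\xi)=|M|\big(H(\psi)-H(\psi|\xi)\big)=|M|\big(H(\xi)-H(\xi|\psi)\big).
$$
This is (\ref{eq:um}), so the process is uniformly mixing.

For amenable $G$ this already gives cpe. Every finite set $F$ contains a suitable $M$ with $|M|\ge|F|/|U|^2$, and it is enough to take for $F$ the sets of a F\o lner sequence, with $\eta=H(\xi)/2$.

{\em Step 2d.} Now fix any sofic approximation. Every non-trivial factor of $\mu_\Gamma\times\beta$ has a $\{0,1\}$-valued observable $\xi$ of variance $b>0$. Choose a $\{0,1\}$-valued function $\psi$ of some $k$-censored content such that $\E(\psi^\circ\xi)\ge b/2$, where $\psi^\circ:=\psi-\E\psi$. Let $U$ be the corresponding set from (A). To prove cpe it suffices to show that
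\begin{equation}\label{eq:sof}
h(\xi,\alpha)\ge \frac{b^2}{64|U|^2}\quad\text{for every observable $\alpha$ with }\xi=q\circ\alpha .
\end{equation}

Fix $\alpha$, $F$ and $\delta$. Approximate $\alpha$ by a local observable $\alpha'$ with the same set of values, and then take $K>k$ large. In this way we obtain two properties under $Y^K_\Gamma$: the distribution of $(\alpha'_g)_{g\in F}$ is within $\delta/2$ of the distribution of $(\alpha_g)_{g\in F}$ under $\mu_\Gamma\times\beta$, and $\E(\psi^\circ q(\alpha'))\ge b/4$.

Carry out the construction of $Y^K_\Gamma$ on $V_i$, with independent inputs at the points $w\in V_i$ and with $w\cdot a$ in place of $ga$. Let $x(w)$ and $\psi^\circ(w)$ be the results of evaluating $\alpha'$ and $\psi^\circ$ at $w$.

For all but $o(|V_i|)$ points $w$, we have $w\cdot e=w$, and the map $g\mapsto w\cdot g$ is injective on $U$ and satisfies $(w\cdot g)\cdot a=w\cdot(ga)$ whenever $g,ga\in U$. For large $i$, a greedy choice among these points gives a set $M$ with $|M|\ge|V_i|/(2|U|^2)$ such that the sets $w\cdot U$, $w\in M$, are disjoint. The proof of (A) used no information about the levels above $k+1$, and it applies to these sets without change. So the variables $\psi^\circ(w)$, $w\in M$, are independent and centred, and each takes its values in an interval of length~1. By Hoeffding's inequality, for every fixed $y\in\{0,1\}^{V_i}$,
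\begin{equation}\label{eq:hoef}
\P\Big(\sum_{w\in M}\psi^\circ(w)y(w)\ge b|M|/8\Big)\le\exp(-b^2|M|/32).
\end{equation}

On the other hand, consider the tuple formed by $x(w)$, $\psi^\circ(w)$ and $(x(w\cdot g))_{g\in F}$. For all but $o(|V_i|)$ points $w$ it has the same distribution as its counterpart on $G$. Each tuple depends on the inputs at a bounded number of points, and the inputs at each point enter a bounded number of tuples. By Chebyshev's inequality, with probability tending to 1 the labelling $x$ is an $(\alpha,F,\delta)$-model and
$$
\sum_{w\in M}\psi^\circ(w)q(x(w))\ge b|M|/8 .
$$
Summing (\ref{eq:hoef}) over the $m_i$ labellings $y$ that come from models, we get $m_i\ge\frac12\exp(b^2|M|/32)$ for large $i$. This gives (\ref{eq:sof}) and completes the proof of (ii).

\medskip
{\em Step 3.} Let $\pi$ be a permutation of $\N$ that carries $\Gamma$ onto $\Gamma'$. For each $k$ choose a permutation $\pi_k$ of $\{0,\dots,k\}$ that agrees with $\pi$ at every $v\le k$ with $\pi v\le k$. Transform a configuration of $\mu_\Gamma$ as follows.

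Keep the switches and their links. At each switch of level $k$, pass the name of $v$ to $\pi_kv$, and the reset of the channel $(u,v)$ to the channel $(\pi_ku,\pi_kv)$. On the levels $k\ge\max(u,v,\pi u,\pi v)$, let the channel $(\pi u,\pi v)$ copy the states of the old channel $(u,v)$; this agrees with the way the names and resets were passed. On the finitely many lower levels where the channel $(\pi u,\pi v)$ is active, compute its states by the rules of Step~1c for $\Gamma'$.

This map commutes with the shifts, and each symbol of the image depends on finitely many symbols of the original. Apply it to $Y^K_\Gamma$. On any given window and for all large $K$, the result coincides with the process $Y^K_{\Gamma'}$ built from the permuted inputs. Hence the map carries $\mu_\Gamma$ to $\mu_{\Gamma'}$.

The map built in the same way from $\pi^{-1}$ and the $\pi_k^{-1}$ restores the names, the resets, and the states of each channel on all high levels. These determine the configuration, so the second map is inverse to the first. This proves (iii).

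\medskip
{\em Step 4.} Fix a channel $c$ and write $\ell=\ell(c)$. Let $y:G\to\Sigma_\ell\cup\{\Box\}$ be any function, regarded as a corrupted copy of the lowest level of this channel. We decode from it {\em lists} $\Lambda_k(h)\subset\Sigma_k$, for $k\ge\ell$ and $h\in G$.

Let $\Lambda_\ell(h)=\{y(h)\}$, or the empty set if $y(h)=\Box$. Given the lists of level $k$, let $\Omega$ be the set of pairs $(a,x)\in L_k\times\F_k$ such that $\Lambda_k(ha^{-1})$ contains a state with link $a$ and value $x$. Define $\Lambda_{k+1}(h)$ as the set of those $s\in\Sigma_{k+1}$ for which at least $t_k$ pairs $(a,x)\in\Omega$ satisfy $x=P_s(\bar a)$. The procedure involves neither $\theta$ nor $\Gamma$, and $\Lambda_k(h)$ depends on $y$ only through a fixed set of at most $\Pi_k$ sites.

{\em Step 4a.} The lists are short, whatever $y$ is:
\begin{equation}\label{eq:list}
|\Lambda_k(h)|\le\Pi_k .
\end{equation}
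This is clear for $k=\ell$. If it holds for $k$, then $|\Omega|\le N_k\Pi_k=\Pi_{k+1}$. Suppose that $\Lambda_{k+1}(h)$ contains $j:=\lceil2\Pi_{k+1}/t_k\rceil$ different states. Each of them accounts for at least $t_k$ pairs in $\Omega$, and any two share at most 96 pairs. By (\ref{eq:n1}), $48(j-1)<96\Pi_{k+1}/t_k<t_k/2$. Therefore
$$
|\Omega|\ge jt_k-96\binom j2>jt_k/2\ge\Pi_{k+1},
$$
which is impossible. So $|\Lambda_{k+1}(h)|\le j-1\le\Pi_{k+1}$.

{\em Step 4b.} Suppose that for every channel $c$ we are given a random function $y^c$, jointly stationary with a configuration of $\mu_\Gamma$. Suppose also that $y^c(e)$ differs from the true symbol of the channel $c$ on level $\ell(c)$ at $e$ with probability at most $1/N_{\ell(c)}$. Let $\Lambda^c_k(h)$ be the lists decoded from $y^c$. Call a switch of level $k$ at $h$ {\em recognized} in the channel $c$ if its state in that channel belongs to $\Lambda^c_k(h)$. We claim the following.
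\begin{quote}
(B) With probability at least $p_0/2$ there is a switch of level 0 at $e$, it has ancestors on all levels, and each of them is recognized in all of its active channels.
\end{quote}

The level $k$ ancestor of such a switch lies in $D_k$. So the probability that this ancestor exists but has no parent is at most $\Pi_k\exp(-N_k^{1/5})$.

Fix $c$. The probability that the ancestor of level $\ell=\ell(c)$ exists but is not recognized is at most $\Pi_\ell/N_\ell\le N_\ell^{-2/15}$. Call a switch {\em lost} if it is recognized and has a parent that is not. By (\ref{eq:val}), a switch of level $k+1$ with at least $t_k$ recognized children is itself recognized. Hence no switch of level $k+1$ has as many as $t_k$ lost children. By stationarity,
\begin{multline*}
\P(\text{there is a lost switch of level $k$ at }e)\\
=\sum_{a\in L_k}\P(\text{there is a lost switch of level $k$ at $a^{-1}$ with link }a)\le t_k\,p_{k+1},
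\end{multline*}
since the sum is the expected number of lost children of a switch of level $k+1$ at $e$. Thus $D_k$ contains a lost switch of level $k$ with probability at most $\Pi_kt_kp_{k+1}\le N_k^{-2/15}$.

Altogether the channel $c$ contributes at most $2\sum_{k\ge\ell(c)}N_k^{-2/15}$ to the probability of failure. There are $(k+1)^2$ channels with $\ell(c)\le k$, so the total is bounded by the left side of (\ref{eq:n2}). A switch of level 0 is present at $e$ with probability $p_0$, and (B) follows.

\medskip
{\em Step 5.} It remains to choose $\theta$ and to prove (iv).

{\em Step 5a.} A {\em trial} consists of integers $m\le m'$, finite graphs $\Delta\subset C_m$ and $\Delta'\subset C_{m'}$, and, for each $c\in C_m$, a function $\phi^c$ with values in $\Sigma_{\ell(c)}\cup\{\Box\}$. Each $\phi^c$ reads a specified finite set of fair bits and of symbols from the channels in $C_{m'}$. There are countably many trials.

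For $v\le m$, let $J_v\subset\{0,\dots,m'\}$ consist of 0 and of all vertices that occur in the channels read by $\phi^{(v,v)}$. A map $f$ on $\{0,\dots,m\}$ is {\em admissible} if $f(v)\in J_v$ for all $v$, and $(f(u),f(v))\in\Delta'$ for all $(u,v)\in\Delta$.

Apply the functions $\phi^c$ to a configuration of $\mu_{\Delta'}\times\beta$, put $y^c(g)=\phi^c_g$, and decode the lists $\Lambda^c_k(h)$. For $k\ge m$, let $S_k$ be the event that there exist a site $h\in D_k$ and elements $z_0,\dots,z_m\in\F_k$ with the following property. For every $(u,v)\in C_m$ the list $\Lambda^{(u,v)}_k(h)$ contains a state with the names $(z_u,z_v)$, whose tag is $\theta_k(z_u,z_v)$ if $(u,v)\in\Delta$.

Write $\P_\theta(S_k)$ for the probability of this event. Let $d\theta$ be the distribution under which all the values of all the functions $\theta_k$ are independent and uniform. We claim the following.
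\begin{quote}
(C) If a trial has no admissible map, then $\int\P_\theta(S_k)\,d\theta\to0$ as $k\to\infty$.
\end{quote}

{\em Step 5b.} To prove (C), let $k$ exceed $m'$ and all the levels read by the functions $\phi^c$. For fixed $\theta$ the event $S_k$ is local. By bounded convergence it is therefore enough to bound its probability under $Y^K_{\Delta'}$, uniformly in $K>k$, with $\theta$ random and independent of the inputs. Constants in $O(\cdot)$ depend only on the trial.

The lists $\Lambda_k^c(h)$, for $c\in C_m$ and $h\in D_k$, depend on $O(\Pi_k^2)$ symbols of levels below $k$. The level $k$ ancestors of the corresponding switches lie in a deterministic set $Q\subset G$ with $|Q|=O(\Pi_k^3)$. Call the pairs
$$
(z^u_k(g),z^v_k(g)),\qquad g\in Q,\ (u,v)\in\Delta',
$$
the {\em queries}. The lists just mentioned are determined by the inputs, by the functions $\theta_j$ with $j\ne k$, and by the values of $\theta_k$ at the queries. By (\ref{eq:list}) they contain $O(\Pi_k^2)$ states in total. Consider three events.
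\begin{enumerate}
\item Two of the names $z^u_k(g)$, where $u\le m'$ and $g\in Q$, coincide. This has probability $O(\Pi_k^6/N_k)$.

\item One of the lists contains a state whose pair of names $(z,z')$ is not a query and whose tag equals $\theta_k(z,z')$. Given the data that determine the lists, the values of $\theta_k$ away from the queries are still uniform. So this has probability $O(\Pi_k^2/N_k)$.

\item For some $v\le m$ and $h\in D_k$, a state in $\Lambda_k^{(v,v)}(h)$ contains a name equal to some $z^u_k(g)$ with $g\in Q$, $u\le m'$ and $u\notin J_v$. The states in a channel do not depend on the names of any vertex other than its two own. Hence the lists $\Lambda_k^{(v,v)}(h)$ are independent of the names $z^u_k(g)$ with $u\notin J_v$. So this has probability $O(\Pi_k^5/N_k)$.
\end{enumerate}

Suppose that $S_k$ occurs, with some $h$ and $z_0,\dots,z_m$, and that none of these three events does. For every edge $(u,v)\in\Delta$, the pair $(z_u,z_v)$ is a query, since the second event fails. In particular, if $v$ is an endpoint of an edge of $\Delta$, then $z_v=z^{f(v)}_k(g)$ for some $f(v)\le m'$ and $g\in Q$. The vertex $f(v)$ is unique, since the first event fails. It belongs to $J_v$, since the third event fails. For the remaining vertices put $f(v)=0$.

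Each query comes from an edge of $\Delta'$, so the uniqueness of $f(u)$ and $f(v)$ gives $(f(u),f(v))\in\Delta'$ for all $(u,v)\in\Delta$. Thus $f$ is admissible, contrary to the assumption. We conclude that $S_k$ is contained in the union of the three events. Its probability is therefore $O(\Pi_k^6/N_k)=O(N_k^{-3/5})$, which proves (C).

{\em Step 5c.} There are countably many trials. By (C) and Fatou's lemma, almost every $\theta$ satisfies
\begin{equation}\label{eq:theta}
\liminf_{k\to\infty}\P_\theta(S_k)=0\quad\text{for every trial with no admissible map.}
\end{equation}
Fix one such $\theta$. This completes the definition of the family $\mu_\Gamma$.

Assume that $\mu_\Gamma$ is a factor of $\mu_{\Gamma'}\times\beta$. For each channel $c$, the symbol of the factor in that channel on level $\ell(c)$ at $e$ is an observable of $\mu_{\Gamma'}\times\beta$. Choose a local observable $\phi^c$ that differs from it with probability at most $1/N_{\ell(c)}$. This choice also fixes a finite set $J_v$ for every $v\in\N$.

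Given $m$, take $m'\ge m$ so that the functions $\phi^c$, $c\in C_m$, read only channels in $C_{m'}$. Consider the trial formed by these functions with $\Delta=\Gamma\cap C_m$ and $\Delta'=\Gamma'\cap C_{m'}$. By Step~2b, the symbols that they read have the same distribution under $\mu_{\Gamma'}\times\beta$ as under $\mu_{\Delta'}\times\beta$.

The functions $y^c(g)=\phi^c_g$ satisfy the assumptions of Step~4b. On the event in (B), the site and the true names of the level $k$ ancestor witness $S_k$. Hence $\P_\theta(S_k)\ge p_0/2$ for all $k\ge m$, and by (\ref{eq:theta}) the trial has an admissible map.

Thus for every $m$ there is a map $f$ on $\{0,\dots,m\}$, with $f(v)\in J_v$, that sends the edges of $\Gamma\cap C_m$ to edges of $\Gamma'$. The sets $J_v$ are finite and do not depend on $m$. By K\"onig's lemma there is a homomorphism from $\Gamma$ to $\Gamma'$. This establishes (iv), and the theorem is proved. \hfill$\Box$

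\end{document}
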